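\documentclass[reqno,11pt]{article}
\usepackage[margin=1.15in,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dr}{\mathrm d}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sh}{\mathsf S}
\newcommand{\Sym}{\mathfrak S}

\begin{document}
\title{Two-term spectral asymptotics for analytic elastic bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the eigenvalue counting function of a homogeneous isotropic elastic body has two-term asymptotics whenever the body has real-analytic boundary and dimension at least three. The boundary may be clamped or free, the Lam\'e coefficients are arbitrary, and the body may be non-convex and have cavities. No hypothesis on billiards is required: we show that the branching billiards of such a body has no absolutely periodic trajectories.
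\end{abstract}

{\small\tableofcontents}

\section{Statement of the problem and main results}\label{sec:main}

The second term in the asymptotics of the natural frequencies of an elastic body is known explicitly, but its existence is conditional on two hypotheses about rays. The purpose of this paper is to remove both hypotheses for analytic bodies. The spectral result is Theorem~\ref{thm:main}; most of the work goes into its dynamical counterpart, Theorem~\ref{thm:billiards}.

Let $\Omega\subset\R^d$ be a bounded connected domain with smooth boundary. Consider the operator
\[
\mathcal L\mathbf u=-\mu\Delta\mathbf u-(\lambda+\mu)\operatorname{grad}\operatorname{div}\mathbf u,
\qquad \mu>0,\quad d\lambda+2\mu>0,
\]
with either the Dirichlet condition $\mathbf u|_{\partial\Omega}=0$ or the free boundary condition
\[
\lambda(\operatorname{div}\mathbf u)\nu+\mu\left(\nabla\mathbf u+(\nabla\mathbf u)^T\right)\nu=0\quad\text{on }\partial\Omega,
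\]
where $\nu$ is the unit normal. For $\aleph\in\{\Dir,\free\}$, let $\mathcal N_\aleph(\Lambda)$ be the number of eigenvalues below $\Lambda$. The formula in question is
\begin{equation}\label{eq:weyl}
\mathcal N_\aleph(\Lambda)=a\Vol_d(\Omega)\Lambda^{d/2}+b_\aleph\Vol_{d-1}(\partial\Omega)\Lambda^{(d-1)/2}+o\left(\Lambda^{(d-1)/2}\right),\qquad\Lambda\to+\infty.
\end{equation}
Put $\alpha=\mu/(\lambda+2\mu)$. The constant $a=(d-1+\alpha^{d/2})/\bigl((4\pi\mu)^{d/2}\Gamma(1+\frac d2)\bigr)$ goes back to Debye and Weyl. Capoferri, Friedlander, Levitin and Vassiliev \cite{CFLV} computed the second coefficients in all dimensions:
\begin{align*}
b_\Dir&=-c_d\left(\frac{4(d-1)}\pi\int_{\sqrt\alpha}^1\tau^{d-2}\arctan r(\tau)\,\dr\tau+\alpha^{\frac{d-1}2}+d-1\right),\\
b_\free&=c_d\left(\frac{4(d-1)}\pi\int_{\sqrt\alpha}^1\tau^{d-2}\arctan\frac{(\tau^{-2}-2)^2}{4r(\tau)}\,\dr\tau+\alpha^{\frac{d-1}2}+d-5+4\gamma_R^{1-d}\right).
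\end{align*}
Here $c_d=\mu^{(1-d)/2}/\bigl(2^{d+1}\pi^{(d-1)/2}\Gamma(\frac{d+1}2)\bigr)$, $r(\tau)=\sqrt{(1-\alpha\tau^{-2})(\tau^{-2}-1)}$, and $\gamma_R^2$ is the root in $(0,1)$ of Rayleigh's cubic $w^3-8w^2+8(3-2\alpha)w+16(\alpha-1)$.

Whether \eqref{eq:weyl} holds is recorded as an open question in \cite[\S1]{CFLV}. What is known is the following theorem of Vassiliev. We recall its terminology in \S\ref{sec:billiards}.

\begin{fact}[{\cite[Theorem 6.1]{Vas84}, in the form stated in \cite[\S\S1--2]{CFLV}}]\label{fact:V}
If the branching billiards of $\mathcal L$ in $\Omega$ has a null set of dead-end initial data and a null set of absolutely periodic initial data, then \eqref{eq:weyl} holds for both boundary conditions.
\end{fact}

Our main results are as follows.

\begin{thm}\label{thm:main}
Let $d\ge3$ and let $\Omega\subset\R^d$ be any bounded connected domain with real-analytic boundary. Then \eqref{eq:weyl} holds for all admissible $\lambda$, $\mu$ and for both boundary conditions.
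\end{thm}

\begin{thm}\label{thm:billiards}
Under the same assumptions, the branching billiards has no absolutely periodic trajectory.
\end{thm}

\begin{rem}[Earlier work]
Even for billiards without branching, the non-periodicity hypothesis is the subject of Ivrii's conjecture \cite{Ivr80,Ivr16}. It is known for convex analytic domains and for certain piecewise smooth ones \cite{Vas84,Vas86,SaVa}, for generic domains \cite{PS}, for period three \cite{Ryc,Vor}, and for period four in the plane \cite{GK}. The recent preprint \cite{Plane} treats ordinary planar billiards; we make no use of it. In elasticity one must also exclude periodic families which convert between longitudinal and transverse waves, and one must do so for every ratio of the two speeds.
\end{rem}

\begin{rem}[Scope]
Trajectories without conversion are covered by Theorem~\ref{thm:billiards}. By \cite{Ivr80}, it therefore also gives two-term asymptotics for the Dirichlet and Neumann Laplacians in the same domains. We do not settle \eqref{eq:weyl} for planar bodies or for boundaries which are only $C^\infty$. Both $d\ge3$ and analyticity are used in an essential way.
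\end{rem}

The idea of the proof is to complexify a family of rays. Each new point of impact, and each new direction after a conversion, is then either transcendental over the previous ones or a root of a polynomial. We show that these polynomials have full symmetric Galois groups, which is incompatible with periodicity. The required transpositions come from rays grazing the boundary, and the geometric task (\S\S\ref{sec:lines}--\ref{sec:blocks}) is to continue such rays backwards without grazing again. The Galois groups are computed in \S\ref{sec:galois}, and non-algebraic boundaries are dealt with in \S\ref{sec:transc}.

Several ingredients are borrowed. Complex billiards were brought to Ivrii's conjecture by Glutsyuk \cite{Glu14}, see also \cite{Wei}. The pair of involutions at a grazing ray is Melrose's \cite{Mel}. Lemma~\ref{lem:berger} is a complex version of Berger's theorem on caustics \cite{Ber}, and Lemma~\ref{lem:critical} is an algebraic relative of Bialy's rigidity theorem for Gutkin billiards \cite{Bia}. The use of transpositions follows the proof of the uniform position theorem \cite[Chapter III]{ACGH}.

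\section{Branching billiards}\label{sec:billiards}

From now on $\Omega$ is as in Theorem~\ref{thm:main} and $m=d-1\ge2$. The dot denotes the complex \emph{bilinear} extension of the scalar product. The two \emph{indices} are $n_P=(\lambda+2\mu)^{-1/2}<n_S=\mu^{-1/2}$.

A trajectory is a broken line in $\overline\Omega$ with vertices $x_j\in\partial\Omega$. Its segment from $x_j$ to $x_{j+1}$ carries a momentum $\xi_j$, pointing along the segment, whose length is one of the indices. The momenta $\xi_{j-1}$ and $\xi_j$ have the same tangential component $p_j$ at $x_j$. An initial datum is \emph{dead-end} if some trajectory issued from it becomes tangent to the boundary or has infinitely many reflections in finite time. A transversally reflected trajectory of period $T$ is \emph{absolutely periodic} if the time $T$ map, defined by following the same sequence of indices, is tangent to the identity to infinite order. See \cite{Vas84}, or \cite[\S2]{LV} for a summary.

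\begin{lem}\label{lem:dead}
Dead-end initial data form a null set.
\end{lem}

\begin{proof}
There are countably many finite sequences of indices, and following one of them transversally is a local diffeomorphism. Hence the data which lead to a tangency form a null set. Suppose that reflections accumulate in finite time. Then the $x_j$ converge and the segments become asymptotically tangent to $\partial\Omega$. Thus $|p_j|-|\xi_{j-1}|$ and $|p_j|-|\xi_j|$ both tend to zero, and the index is eventually constant. From then on we have a dead-end trajectory of the ordinary billiards, and these form a null set \cite[\S1.3 and Appendix D]{SaVa}.
\end{proof}

Theorem~\ref{thm:main} follows from Fact~\ref{fact:V}, Lemma~\ref{lem:dead} and Theorem~\ref{thm:billiards}. The rest of the paper proves the last of these.

To each component of $\partial\Omega$ we attach a connected complex hypersurface $M$, called a \emph{mirror}. If the component lies on an algebraic hypersurface, $M$ is the set of smooth points with non-isotropic normal of its Zariski closure in $\C^d$. We then call $M$ \emph{algebraic}; it is either a \emph{quadric} (necessarily an ellipsoid, possibly a sphere) or a \emph{higher} mirror, of degree at least three. Otherwise $M$ is a small complexification of the component, and is called \emph{transcendental}.

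We write $\Sh=\dr\nu$ for the shape operator, and call a hypersurface \emph{curved} if $\Sh$ is generically invertible. A tangent direction $v$ is \emph{asymptotic} if $v\cdot\Sh v=0$.

\begin{lem}\label{lem:mirrors}
Every mirror is curved. On a mirror which is not a quadric, a generic asymptotic line of each family is non-isotropic and has contact of order exactly three.
\end{lem}

\begin{proof}
A compact hypersurface has an open set of elliptic points. There the cone of asymptotic directions is irreducible if $d\ge4$, and consists of two conjugate lines if $d=3$. So if either assertion about asymptotic lines fails for one family, it fails for the whole cone. In the first case the mirror is totally umbilical. In the second its cubic form is divisible by the second fundamental form, and it is a quadric by the Maschke--Pick--Berwald theorem \cite[Chapter II]{NS}.
\end{proof}

Fix a transversally reflected trajectory. For the neighbouring ones with the same indices, $x_j$ and $\xi_j$ are analytic functions of $2m$ parameters, which we complexify. The pairs
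\[
\dots,\ (x_j,\xi_{j-1}),\ (x_j,\xi_j),\ (x_{j+1},\xi_j),\ \dots
\]
are called \emph{incidences}. Two consecutive incidences share a \emph{node}, which is alternately a \emph{vertex} $(x,p)$ and a \emph{ray} $(\xi,x\wedge\xi)$. Every incidence and every node is a local coordinate system for the family. A \emph{string} is a finite sequence of consecutive incidences. Strings may be read in either direction, since trajectories are reversible.

\section{Hypersurfaces in the space of lines}\label{sec:lines}

Let $Y$ be the variety of lines in $\C^d$. For a mirror $M$ put $W_M=M\times\PP^{m}$, and let $\pi:W_M\to Y$ send $(x,v)$ to the line $x+tv$. Let $H_M\subset W_M$ be the hypersurface $v\cdot\nu=0$. For algebraic $M$, the closure $G_M$ of $\pi(H_M)$ is its \emph{tangent complex}. Rays and incidences of a given index form double covers of the non-isotropic parts of $Y$ and $W_M$. Orientations play no role in this section and the next, and we use the same letter for a hypersurface and its lift.

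A tangent vector to $Y$ at the line $x+tv$ is a field $J(t)=A+tB$, taken modulo $v$. We call it \emph{focal} if $A$ and $B$ are proportional modulo $v$. The form $\theta=\xi\cdot\dr x$ defines the symplectic form $\dr\theta$ on rays, vertices and incidences, and every hypersurface in these spaces is foliated by its characteristics. At a line tangent to $M$ at $t=0$, the tangent complex has conormal $J\mapsto\nu\cdot J(0)$ and characteristic field $J=t\nu$, which is focal. In particular, a generic tangent line has only one point of tangency.

\subsection{Two involutions}

Let $R:W_M\to W_M$ be the reflection of $v$ in $T_xM$. A point $(x,v)\in H_M$ with $v$ not asymptotic is a \emph{fold}. Near a fold, $\pi$ is a double cover branched along $H_M$; let $\iota$ be its deck involution, and put $\beta=R\iota$. Both $R$ and $\iota$ fix $H_M$ pointwise, so $\beta$ has unipotent differential at a fold. For a quadric, $\iota$ and $\beta$ are birational maps.

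\begin{lem}\label{lem:unipotent}
A germ of an analytic set at a fold which is invariant under $\iota$ and under some $\beta^k$, $k\ne0$, is invariant under $R$. The same holds in the tangent bundle $TW_M$, at the zero vector over a fold.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the ideal of the germ, $f\in\mathfrak a$, and $\mathfrak m$ the maximal ideal. Modulo $\mathfrak m^r$ the action of $\beta$ is unipotent, so $f\circ\beta^j$ is a polynomial in $j$. It lies in $\mathfrak a+\mathfrak m^r$ for $j\in k\mathbb Z$, hence for $j=1$. As $r$ is arbitrary, the germ is invariant under $\beta$.
\end{proof}

The next lemma is proved in Appendix~\ref{app:berger}.

\begin{lem}\label{lem:berger}
Let $M$ and $S$ be germs of curved hypersurfaces, analytic or formal. Suppose that the lines tangent to $S$ meet $M$ transversally and, after reflection in $M$, form a hypersurface with focal characteristic field. Then $M$ and $S$ are quadrics.
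\end{lem}

\subsection{Common tangents and critical lines}

A \emph{tangential family} is an irreducible hypersurface $C$ of $H_M$ which dominates $M$. If $M$ is not a quadric, then $\dim\pi(C)=2m-2$ by Lemma~\ref{lem:mirrors}. The germ of a tangent complex $G_S$ at a line is a union of branches, indexed by the \emph{contact elements} of the line. These are the pairs (point on the line, hyperplane containing the line) which belong to the projective conormal variety of $S$.

\begin{lem}\label{lem:common}
Let $C$ be a tangential family of a higher mirror $M$, and let $S$ be a curved algebraic hypersurface, possibly equal to $M$. Suppose that a generic line of $C$ has a contact element $(z,\Pi)$ with $S$ other than $(x,T_xM)$. Then $z$ is a generic point of $S$, and the line is asymptotic neither at $x$ nor at $z$. The corresponding branch of $G_S$ is smooth and transversal to $\pi(H_M)$.
\end{lem}

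\begin{proof}
The conormal variety has dimension $m$, and each of its elements carries a $\PP^{m-1}$ of lines. If $(z,\Pi)$ were not generic, $\pi(C)$ would be a union of open pieces of these spaces, and $x\ne z$ because $C$ dominates $M$. On one such piece $x$ describes a hypersurface of $\Pi$ transversal to the lines. Hence $T_xM=\Pi$ along a set of dimension $m-1\ge1$, which is impossible for curved $M$.

Suppose that $v$ is asymptotic at $x$. Varying the identity $v\cdot\nu=0$ shows that the tangent space of $\pi(C)$ is given by
\begin{equation}\label{eq:flex}
\nu\cdot J(0)=0,\qquad \nu\cdot J'+\Sh v\cdot J(0)=0.
\end{equation}
Since $\Sh v$ is not proportional to $\nu$, the only combinations of these covectors of the form $\eta\cdot J(t)$ are the multiples of the first. But the covector defined by $(z,\Pi)$ has this form and annihilates the tangent space. This is a contradiction. The same argument applies at $z$. The two branches are therefore smooth, and their conormals differ.
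\end{proof}

Let $n\ne n'$ be the two indices. An incidence of index $n$ is \emph{critical} if $p\cdot p=n'^2$. In $W_M$ this is the $R$-invariant hypersurface
\[
q_x(v):=(v\cdot\nu)^2-\kappa\,v\cdot v=0,\qquad\kappa=1-n'^2/n^2\notin\{0,1\}.
\]
It is smooth, and meets $H_M$ only in isotropic directions.

\begin{lem}\label{lem:critical}
Let $M$ be a mirror which is not a quadric, and let $G\subset Y$ be an algebraic hypersurface. Then $\pi^{-1}(G)$ has a non-critical component which dominates $M$.
\end{lem}

\begin{proof}
Let $f(x,v)$ be the equation of $G$ in Pl\"ucker coordinates. If the claim fails, then $f(x,v)=c(x)q_x(v)^e$ on $W_M$, with $e\ge1$. The function $f(x,\dot x)$ is constant along geodesics of $M$, because $f(x+tv,v)=f(x,v)$, the acceleration is normal, and $q_x$ is even in $v\cdot\nu$. So $c$ is constant, and $q_x(v)^e=q_{x'}(v)^e$ whenever $x,x'\in M$ lie on a line of direction $v$. Arbitrarily close to a generic asymptotic line there are lines tangent at $x$ and transversal at a nearby point $x'$. For these $q_{x'}(v)/q_x(v)$ is close to $1$ but different from it, a contradiction.
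\end{proof}

\subsection{Exact hypersurfaces}

Call an irreducible algebraic hypersurface of rays, vertices or incidences \emph{exact} if its generic characteristic is an algebraic curve on which $\theta$ has an algebraic primitive. The points whose characteristics have this property form a countable union of constructible sets, so it suffices to test it at very general points of a small open piece. Passing to a neighbouring incidence changes $\theta$ by the differential of an algebraic function. Hence exactness and non-exactness are preserved by transversal passage through algebraic mirrors.

\begin{lem}\label{lem:exact}\
\begin{enumerate}[(a)]
\item The lines meeting an irreducible subvariety of codimension two in $\PP^d$ form an exact hypersurface. So do the vertices or incidences lying over an irreducible hypersurface of an algebraic mirror.
\item No real geodesic of a mirror is an algebraic curve with algebraic arclength. Consequently, if $M$ is an algebraic mirror or any real sphere, then $G_M$ and $\{p\cdot p=n^2\}$ are not exact.
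\end{enumerate}
\end{lem}

\begin{proof}
(a) The characteristics are plane pencils of lines, or lie in the fibres $x=\mathrm{const}$.

(b) A geodesic is an analytic, bounded function on $\R$ with unit speed. If it were algebraic, its derivative would tend to zero at infinity. The characteristics of the hypersurfaces in question are geodesics, with $\theta$ proportional to arclength, and their real points are Zariski dense.
\end{proof}

By (a), a generic line of a non-exact hypersurface $G$ meets the projective closure of an algebraic mirror $M$ only at points of $M$ itself. These points are all simple unless $G=G_M$. This is how we shall avoid singular, isotropic and infinite points.

\section{Continuation of rays through blocks}\label{sec:blocks}

\subsection{Blocks}

Two consecutive incidences are \emph{linked} in any of the following cases:
\begin{enumerate}[(i)]
\item they share a vertex and have the same index;
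\item they share a vertex on a sphere;
\item they share a ray, and lie on the same algebraic mirror or on confocal ellipsoids. Concentric spheres count as confocal.
\end{enumerate}
The maximal linked parts of a string are its \emph{blocks}. A block is called transcendental, higher or quadric according to its mirrors. It has a left node and a right node.

Quadric blocks have first integrals. On an ellipsoid $x\cdot Ax=1$ put $\delta=Ax\cdot\xi$. Then $\delta^2$ is the function
\[
\Delta=(Ax\cdot\xi)^2-(x\cdot Ax-1)\,\xi\cdot A\xi
\]
of the ray, and the sign of $\delta$ selects one of the two intersection points. We use two classical facts, see \cite[Chapter 4]{Tab} and \cite{Glu20}. Reflection in a confocal ellipsoid preserves $\Delta$. The billiard maps of two confocal ellipsoids commute; being an algebraic identity, this holds for all complex rays marked with values of the two square roots $\delta$.

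For concentric spheres we normalise differently: $\delta=x\cdot\xi$ and $\Delta=\rho^2-h^2$, where $\rho$ is the product of the index and the radius, and $h^2=(x\wedge\xi)\cdot(x\wedge\xi)$. The bivector $x\wedge\xi$ is preserved even when the index changes.

Thus a quadric block involves finitely many square roots $\delta_i=\sqrt{\Delta_i}$, one for each ellipsoid or each value of $\rho$. Each of its incidences has $\delta=\pm\delta_i$, with a sign prescribed by the real trajectory. Since $\Omega$ is connected, the block involves at most two mirrors. If there are two, the larger is the outer boundary and the smaller bounds a cavity. On any one mirror, all incoming incidences have one sign and all outgoing ones the other.

A \emph{continuation} through a block of a point of its right node is a sequence of complex incidences which ends there and follows the pattern of the block. It has the same mirrors, indices and shared nodes, consecutive incidences are distinct, and in a quadric block the same signs are prescribed. It is \emph{regular} if all its incidences are transversal.

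Let $s_0$ denote $\iota$ if the left node is a ray, and $R$ if it is a vertex.

\begin{lem}\label{lem:two}
Let $M$ be the first mirror of a block. There are $k\ne0$ and an involution $\sigma$ of $W_M$ such that
\begin{equation}\label{eq:two}
(s_0\sigma)^2=\beta^{2k},
\end{equation}
and such that a generic point and its image under $\sigma$ start two continuations with the same right end. For a quadric block $\sigma$ is birational; otherwise it is defined near any fold. For a block of spheres we assume that the left node is a ray, and replace $M$ by a suitable concentric sphere, on which a point of that ray is marked.
\end{lem}

\begin{proof}
Suppose first that the block has $k$ incidences, all with the same mirror and index. Attach to its nodes the alternating involutions $s_0,\dots,s_k\in\{\iota,R\}$, and put $\sigma=s_1\cdots s_{k-1}s_ks_{k-1}\cdots s_1$. Then $s_0\sigma=\beta^{\pm k}$. If a second confocal ellipsoid occurs, its billiard map commutes with $R$ and $\iota$ and cancels from this word. The same formula then holds, with $k$ the number of incidences on $M$.

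For spheres, the whole block lies in a plane through the centre. Let $\cos\vartheta_\rho=\delta_\rho/\rho$. Modulo $\pi$ and up to an overall sign, the block turns the ray through the angle $\sum_\rho k_\rho\vartheta_\rho$. Here $k_\rho$ is the number of incidences with the given $\rho$ on the outer boundary, minus their number on a cavity. Changing the sign of $\delta_\rho$ therefore gives \eqref{eq:two} with $k=\pm k_\rho$, for the sphere of radius $\rho/n$, where $n$ is the index of the left ray. If all $k_\rho$ vanished, both spheres would occur, the outer one only with index $n_P$ and the inner one only with index $n_S$. This is impossible, because some ray joins the two.
\end{proof}

The \emph{glancing hypersurfaces} of a quadric block, at either of its nodes, are the sets $\Delta_i=0$. That of a higher block of index $n$ is $G_M$ at a ray and $\{p\cdot p=n^2\}$ at a vertex. An \emph{obstacle} for an algebraic block is a hypersurface at its left node of the following kind.
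\begin{itemize}
\item At a ray: a tangent complex $G_S$, where $S$ is an algebraic mirror or a real sphere. For a quadric block we require that $S$ is not confocal with its mirrors.
\item At a vertex where the index changes, on a mirror other than a sphere: a glancing hypersurface of the preceding block.
\end{itemize}
The next two subsections prove the following statement.

\begin{prop}\label{prop:path}
Consider an algebraic block and finitely many obstacles.
\begin{enumerate}[(a)]
\item Let $G$ be a non-exact hypersurface at the right node which is not glancing for the block. Then a generic point of $G$ has a regular continuation whose left end lies on no obstacle.
\item Suppose that the block is higher and that its right node is a ray. Then the same holds for a generic point of $G_M$, with a suitable choice of a transversal last incidence.
\end{enumerate}
\end{prop}

The regular continuations which avoid the obstacles form a variety \'etale over the right node. It is therefore enough to find one such continuation of one point of $G$.

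\subsection{Higher blocks}

In case (a), the preimage of $G$ in $W_M$ dominates $M$ by Lemma~\ref{lem:exact}(a), and does not contain $H_M$. Its fibres are hypersurfaces in $\PP^m$ and $m\ge2$, so it contains a tangential family $C$. We work near a generic point $c$ of $C$.

\medskip
\noindent\textbf{Case 1}: \emph{$c$ is a fold}. Take an irreducible germ of the preimage which contains $C$, and carry it to the first incidence by the involutions $s_i$. We obtain a germ $A\ne H_M$ containing $C$. Both $A$ and $\sigma A$ start generically regular continuations of points of $G$. We are done unless both lie over obstacles, which we now assume.

If the left node is a ray, then by Lemma~\ref{lem:common} each of $A$, $\sigma A$ is the full preimage of a smooth branch transversal to $\pi(H_M)$. Both are thus $\iota$-invariant. By \eqref{eq:two} and Lemma~\ref{lem:unipotent}, $A$ is $R$-invariant. Lemma~\ref{lem:berger} then says that $M$ is a quadric, a contradiction.

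If the left node is a vertex, then $A=\sigma A$ is the germ of the critical hypersurface. It is invariant under $R$ and a power of $\beta$, hence under $\beta$ and $\iota$ by the proof of Lemma~\ref{lem:unipotent}. So every incidence of our continuation is critical. The critical lines do not form $G_M$, by Lemma~\ref{lem:berger}, and their hypersurface is not exact. By Lemma~\ref{lem:critical}, a generic critical line has a transversal non-critical intersection with $M$. Use this point as the first incidence, and keep the others.

\medskip
\noindent\textbf{Case 2}: \emph{$C$ consists of asymptotic lines}. A nearby line meets $M$ locally in three points. With a suitable coordinate $\tau$ along the line, they are the roots of $\tau^3+a\tau+b$, where $a,b$ are functions of the line vanishing at $c$. The function $u=3\tau^2+a$ is a local equation of $H_M$, and
\[
u\circ R=-u+O(u^2),\qquad\tau\circ R=\tau+O(u).
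\]
The other two roots coincide exactly when $u=\frac94\tau^2$; we then say that the incidence is \emph{tangent elsewhere}. Suppose that the \emph{reflected} incidence is tangent elsewhere along an arc tending to $c$. Then
\begin{equation}\label{eq:bad}
u/\tau^2\to-\tfrac94,\qquad\text{that is,}\qquad a/\tau^2\to-\tfrac{21}4 .
\end{equation}
In particular, an incidence and its reflection cannot both be tangent elsewhere along a hypersurface through $c$. Nor can \eqref{eq:bad} hold for two distinct roots. Indeed, their ratio would tend to $\pm1$, and $\tau_1^2+\tau_1\tau_2+\tau_2^2=-a$ would give $\frac{21}4\in\{1,3\}$.

Now continue backwards using only the three local points. If the right node is a vertex, begin with whichever of its two incidences is not tangent elsewhere. On each ray at least two simple roots are available, and we choose one whose reflection is not tangent elsewhere. The continuation is regular, and every hypersurface which it describes contains $C$ or $\pi(C)$. By Lemma~\ref{lem:common}, the only branch of a tangent complex through $\pi(C)$ is the local branch of $G_M$, which we have avoided. The critical hypersurface does not contain $C$, by Lemma~\ref{lem:mirrors}. This proves (a) for higher blocks.

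For (b), start the construction of Case 2 from the hypersurface $u=\frac94\tau^2$. Its reflection is not tangent elsewhere.

\subsection{Quadric blocks}

All continuations of a generic point of $G$ are regular, by Lemma~\ref{lem:exact}(a) and because no $\Delta_i$ vanishes. Let $Q$ be the quadric given by Lemma~\ref{lem:two}. Suppose that all continuations end on obstacles, and let $A\subset W_Q$ be the hypersurface described by one of them. Then $A$ and $\sigma A$ both lie over obstacles. By part (a) of the next lemma both are $s_0$-invariant. So $A$ is invariant under $\beta^{2k}$, contrary to part (b).

\begin{lem}\label{lem:quadric}
Let $A\subset W_Q$ be the preimage of an obstacle. Then
\begin{enumerate}[(a)]
\item $A$ is irreducible;
\item $A$ is not invariant under any $\beta^k$, $k\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let the obstacle be $G_S$. For generic $z\in S$ we have $z\notin Q$, and $T_zS$ is not tangent to $Q$. So the discriminant of $Q$ is a non-degenerate quadratic form on $T_zS$. It is not a square, which proves irreducibility.

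The critical hypersurface is irreducible. The remaining obstacle consists of the vertices whose line of index $n'$ touches a confocal ellipsoid $Q_s$, $s\ne0$, where $Q=Q_0$. Let $s_1,\dots,s_m,0$ be the elliptic coordinates of $x\in Q$, and use the corresponding orthonormal frame. Jacobi's equation of the tangent cone gives the equation of $A$:
\[
\sum_{i=1}^m\left(\frac1{s_i-s}+\frac\kappa s\right)v_i^2-\frac{1-\kappa}s\,v_d^2=0.
\]
The rank of this form is at least two. If it exceeds two, we are done. If it equals two, only one $s_i$ is non-constant, and the ratio of the two non-zero coefficients has a simple pole along $Q\cap Q_s$. The frame is regular there, so the two linear factors are conjugate.

(b) Assume invariance. Suppose first that the obstacle is $G_S$ with $S$ a higher mirror. The lines tangent to $Q$ include a tangential family of $S$. By Lemma~\ref{lem:common}, $A$ contains a fold of $Q$. Lemmas~\ref{lem:unipotent} and~\ref{lem:berger} show that $S$ is a quadric, a contradiction.

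In the other cases we restrict to a principal two-dimensional plane $\Pi$ of $Q$. The incidences in $\Pi$ are preserved by $\beta$, and $A$ cuts out a curve among them. Let $\Gamma$ be a component of this curve whose generic point has a well-defined forward orbit. Then $\Gamma$ is periodic. If the integral $\delta^2$ were not constant on $\Gamma$, a power of $\beta$ would fix $\Gamma$ pointwise, and would thus have a fixed point on a generic level curve. By Poncelet's theorem \cite{GH}, this power would be the identity of the planar billiards, which is false near tangency. Hence
\begin{equation}\label{eq:poncelet}
\delta^2\text{ is constant on }\Gamma .
\end{equation}
The orbit is well defined if $\Gamma$ contains an arc of real chords. It is also well defined if $\theta|_\Gamma$ has no algebraic primitive, for then no iterate of $\Gamma$ is a pencil.

For an obstacle at a vertex, choose $\Pi$ so that $Q\cap\Pi$ is not a circle. The lines of index $n'$ touch an ellipse, so $\theta|_\Gamma$ has a non-zero period, and their integral $\delta'^2$ is constant on $\Gamma$. But $\delta^2-\delta'^2=(n^2-n'^2)\,Ax\cdot Ax$, where now $A$ is the matrix of $Q$. This is not constant, contradicting \eqref{eq:poncelet}.

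Finally, let the obstacle be $G_S$ with $S$ an ellipsoid. Either $S\cap\Pi$ is homothetic over $\C$ to a real ellipse and $\Gamma$ consists of its tangents, or $\Pi$ touches $S$ and $\Gamma$ is a real pencil. By \eqref{eq:poncelet}, either $S\cap\Pi$ is confocal with $Q\cap\Pi$, or $\Pi$ touches $S$ at a focus $z$ of $Q\cap\Pi$. In the latter case a principal axis touches $S$ at $z$. A non-degenerate central conic is not tangent to its axis, so every principal plane through this axis touches $S$ at $z$. This is absurd. All principal sections are therefore confocal, and $S$ is confocal with $Q$, which was excluded.
\end{proof}

This completes the proof of Proposition~\ref{prop:path}.

\subsection{Transcendental mirrors}

Let $M$ be transcendental. We consider irreducible hypersurfaces $A\subset W_M$ which dominate $M$. The image $\pi(A)$ is either Zariski dense in $Y$ or has an algebraic hypersurface as its closure. The tangent lines are dense, since otherwise the point of tangency would be an algebraic function of the line.

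\begin{prop}\label{prop:trans}
At a vertex on $M$, suppose either that the outgoing line describes a non-exact algebraic hypersurface $G$, or that the incoming incidence describes the critical hypersurface. Then there is a generically transversal continuation, dominating $M$, whose incoming lines either are Zariski dense, or describe a non-exact hypersurface which is not the tangent complex of a curved algebraic hypersurface.
\end{prop}

\begin{proof}
We start with two observations.

\emph{If neither $\pi(A)$ nor $\pi(RA)$ is dense, then they have the same closure.} Both closures contain $\pi(C)$ for a tangential family $C$. If they differed, $\pi(C)$ would be open in an algebraic variety. Its conormal plane contains $\nu\cdot J(0)$. A plane of covectors contains only finitely many directions of the form $\eta\cdot J(t)$, unless all its elements have the same $t$ or the same $\eta$. The last alternative would give $\nu\cdot J'=0$ on $C$, that is, $\Sh v=0$. So $x$ is an algebraic function of the line, and $M$ is algebraic, a contradiction.

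By Lemma~\ref{lem:berger}, this common closure is not the tangent complex of a curved algebraic hypersurface.

\emph{If the common closure is exact, then along a generic characteristic of $A$ the triple $(x,\nu,\xi)$ describes an algebraic curve, on which $\theta$ has an algebraic primitive.} Indeed, the line and its reflection move on algebraic curves $\Gamma,\Gamma^*$. The form $\theta$ has algebraic primitives $\phi,\phi^*$ on the two ruled surfaces. Along the characteristic the two lines meet at $x$, and $\phi-\phi^*$ is constant there. If these two algebraic conditions define a curve in $\Gamma\times\Gamma^*$, we are done, because $\nu$ is proportional to $\xi-\xi^*$. Otherwise $(\xi-\xi^*)\cdot\dr x=0$ on an open part of $\Gamma\times\Gamma^*$. Moving one line at a time shows that $x$ is constant, and the claim is again clear.

If $A$ is critical, then $RA=A$ and its characteristics are geodesics. The proposition follows from the two observations and Lemma~\ref{lem:exact}(b).

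Otherwise choose a non-critical component $A$ of $\pi^{-1}(G)$, by Lemma~\ref{lem:critical}. If the index does not change, the incoming lines are dense or describe $G$ again, and the first observation applies. If the index changes, we may choose between two sets of incoming incidences, $A'$ and $RA'$. If one of them has dense image, take it. If not, they have a common closure. Were it exact, the second observation would show that $G$ is exact, because the outgoing line is an algebraic function of $(x,\nu,\xi)$ and $\theta$ is unchanged.
\end{proof}

\section{Galois groups}\label{sec:galois}

For a vertex $x$, let $K$ be the field generated over $\C$ by the coordinates of $x$ and all derivatives at $x$ of a function whose graph is the mirror. For an algebraic mirror this is its function field. The field of an incidence is $K(\xi)$, that of a vertex is $K(p)$, and that of a ray is $\C(\xi,x\wedge\xi)$. The field of a string is the compositum of the fields of its incidences. All these are fields of meromorphic germs, closed under differentiation in the coordinates of any of their nodes.

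A \emph{step} adjoins the next incidence to a string. A step along a ray to a transcendental mirror is called \emph{transcendental}. Every other step adjoins a root of a polynomial, as follows.
\begin{itemize}
\item Along a ray, take the equation of the new mirror restricted to the ray. If the mirror is the same as the previous one, divide out the known root.
\item At a vertex where the index changes, take the quadratic equation for the new normal component. If the index does not change, the step has degree one.
\item As an exception, a step inside a quadric block has degree one if its $\delta_i$ has already occurred in the block.
\end{itemize}
A string is \emph{admissible} if in each of its substrings, read in either direction, every transcendental step adjoins a point which is transcendental over the preceding field. We shall see in \S\ref{sec:transc} that this is always so.

\begin{lem}\label{lem:indep}
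Let $F$ be the field of a ray, and let $L\supset F$ be a differential field of meromorphic germs. If a vertex $x$ of the ray is transcendental over $L$, then $K(\xi)$ is linearly disjoint over $F$ from the algebraic closure of $L$. If $x$ is algebraic over $L$, then so is $K$.
\end{lem}

\begin{proof}
The second claim holds because $K$ is generated by derivatives of $x$. For the first, let $t$ be the parameter of $x$ on the ray. The $m$ derivations which rotate the ray about $x$ annihilate $K$ and preserve $L(t)$. Regard $t$ as an independent variable. A constant of these derivations in $L(t)$ is then a meromorphic function of the point of $\C^d$ alone, and it is rational along an open set of lines. By the theorem on separately rational functions \cite[Chapter IX]{BM}, it is rational. The constants of an extension of a differential field are linearly disjoint from that field over its own constants \cite[Chapter II]{Kol}. So $K$ and $L(t)$ are linearly disjoint over $\C(x)$. Since $\C(x,\xi)=F(t)$, it follows that $K(\xi)$ and $L$ are linearly disjoint over $F$. Finite extensions of $L$ are fields of germs at nearby points, and the same argument applies to them.
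\end{proof}

\begin{prop}\label{prop:galois}
In an admissible string, the polynomial of every step of degree $N$ has Galois group $\Sym_N$ over the field of the preceding incidences.
\end{prop}

\begin{proof}
We use induction on the length, for both directions at once. Let the string be $I_1,\dots,I_{j+1}$, and let $P$ be the polynomial of its last step, of degree $N\ge2$. Let $E_i$ be the field of $I_i,\dots,I_j$, and let $E_{j+1}$ be the field of the node between $I_j$ and $I_{j+1}$.

\medskip
\noindent\textbf{Step 1}: \emph{A transposition}. The coefficients of $P$ lie in $E_{j+1}$, unless a known root has been divided out, in which case they lie in $E_j$. Over this field the Galois group is $\Sym_N$. This is clear for $N=2$, and follows from the uniform position theorem \cite[Chapter III, \S1]{ACGH} otherwise. Exactly two roots merge, with a simple zero of the discriminant, along one of the following hypersurfaces:
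\begin{itemize}
\item the tangent complex of the new mirror;
\item the set $p\cdot p=n^2$, where $n$ is the new index;
\item the set of incidences in Proposition~\ref{prop:path}(b).
\end{itemize}
Let $\mathfrak v$ be the order of vanishing along this hypersurface. The hypersurface is not exact, by Lemma~\ref{lem:exact}(b). In the first two cases it is not glancing for the block of $I_1,\dots,I_j$ which contains $I_j$. This follows from the definition of blocks and, at a vertex on an ellipsoid, from the formula for $\delta^2-\delta'^2$ in the proof of Lemma~\ref{lem:quadric}.

\medskip
\noindent\textbf{Step 2}: \emph{Extension of $\mathfrak v$}. We extend $\mathfrak v$ to $E_j,E_{j-1},\dots,E_1$ without enlarging its value group. By induction, the polynomials of the backward steps are irreducible. Hence any simple root of the reduction of such a polynomial defines an unramified extension of $\mathfrak v$. Thus we may follow any regular continuation of the generic point.

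At a transcendental step, a component of $\pi^{-1}(G)$ which dominates the mirror defines a valuation of $K(\xi)$. It is unramified over the field of the ray, because the equation of $G$ has no multiple factors at a generic point $x\in\C^d$. By Lemma~\ref{lem:indep}, it can be combined with $\mathfrak v$ without enlarging the value group.

We pass through the blocks one at a time, using Propositions~\ref{prop:path} and~\ref{prop:trans}. As obstacles we take the glancing hypersurfaces of the next block to the left. On arrival at that block we then have a non-exact, non-glancing hypersurface, and can go on. It may also happen that $\mathfrak v$ becomes trivial on the field of a ray. From then on all polynomials have separable reductions, and we keep $\mathfrak v$ trivial on the remaining incidences.

Suppose that the step from $I_2$ to $I_1$ has a polynomial $P_1$. We can arrange that its reduction is separable. If $\deg P_1\le2$, this follows from regularity. Otherwise $I_1$ is reached along a ray and lies on a higher mirror $S$. We then apply the construction to $I_2,\dots,I_j$, with $G_S$ as the last obstacle.

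\medskip
\noindent\textbf{Step 3}: \emph{Conclusion}. If $j=1$ and a root was divided out, Step 1 has proved the claim. Otherwise $P$ has group $\Sym_N$ over $E_2$, by induction or by Step 1. If the step to $I_1$ is transcendental, the group does not change, by Lemma~\ref{lem:indep}. If it is not, the inertia group of $\mathfrak v$ over $E_2$ acts on the roots of $P$ through a transposition, and fixes the roots of $P_1$. So the group of $P$ over the splitting field of $P_1$ is a normal subgroup of $\Sym_N$ containing a transposition. It is therefore $\Sym_N$.
\end{proof}

Proposition~\ref{prop:galois} and Lemma~\ref{lem:indep}, applied step by step, give the following.

\begin{fact}\label{fact:disjoint}
If an admissible string is cut at a node between two blocks, the fields of the two parts are linearly disjoint over the field of that node.
\end{fact}

\section{Transcendental steps and the proof of Theorem~\ref{thm:billiards}}\label{sec:transc}

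\subsection{Every string is admissible}

\begin{prop}\label{prop:adm}
Every string is admissible.
\end{prop}

We first treat two points on one ray.

\begin{lem}\label{lem:pair}
Let $x\ne x'$ be vertices on the same ray, with fields $K,K'$ contained in some differential extension of the field of the ray. If the mirror of $x'$ is transcendental, then $x'$ is transcendental over $K(\xi)$.
\end{lem}

\begin{proof}
The rotations about $x$ annihilate $K$ and move $x'$ in $m$ independent directions. Suitable combinations of them are therefore the coordinate derivations of $K'$, whose field of constants is $\C$. So $K$ and $K'$ are linearly disjoint over $\C$. If $x'$ were algebraic over $K(\xi)$, then $K'$ would have transcendence degree at most $m$, and its mirror would be algebraic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
Take a shortest string whose last step is transcendental but adjoins a point $x'$ algebraic over the preceding field. Let $x$ be its first vertex, and let $K,K'$ be the fields of $x,x'$. By Lemma~\ref{lem:pair}, the string has interior incidences. They form an admissible string; let $L$ be its field.

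By minimality, $x'$ is transcendental over $L$. So the first incidence is transcendental over $L$, which means that $x$ lies on a transcendental mirror $S$ and is joined to the interior by a ray. Let $F$ and $F'$ be the fields of the first and last rays. If $x$ were transcendental over $LK'$, Lemma~\ref{lem:indep} would make $LK$ and $LK'$ linearly disjoint over $L$. Hence the situation is symmetric:
\begin{equation}\label{eq:inter}
K'\text{ is algebraic over }LK,\qquad K\text{ is algebraic over }LK'.
\end{equation}

\noindent\textbf{Step 1}: \emph{Ramified branches}. Let $\Bbbk\supset\C$ be an algebraically closed field with $2m-1$ commuting derivations. Together with $\partial_\zeta$, they act on Puiseux series in $\zeta$ over $\Bbbk$. A \emph{branch} of $x$ is an embedding of $K(\xi)$ in some $\Bbbk((\zeta^{1/e}))$ such that
\begin{itemize}
\item $F$ is mapped into $\Bbbk[[\zeta]]$, and the Jacobian of the coordinates of the ray is a unit;
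\item the embedding commutes with differentiation in these coordinates.
\end{itemize}
The branch is \emph{ramified} if the series for $x$ contains a fractional power. Its \emph{direction} is the characteristic direction of the hypersurface $\zeta=0$. It is a $\Bbbk$-line in the tangent space to $Y$ at its generic point. Let $\mathcal J$ be the smallest closed cone, defined over $F$, which contains the directions of all ramified branches. Define $\mathcal J'$ in the same way from $x'$, over $F'$.

The tangent lines of $S$ are Zariski dense, so expansion near a fold of $S$ gives a ramified branch. Hence $\mathcal J$ contains the characteristic field of the tangent lines of $S$.

All elements of $\mathcal J$ are focal. To see this, write the line as $(q+tu,t)$ with $q,u\in\C^m$, where $t$ is the parameter of $x$. Rotation about $x$ fixes $x$, which means that $\partial_ut=t\,\partial_qt$. If the series $t$ has no pole and has constant term $t_0$, the lowest fractional power in this equation gives $\partial_u\zeta=t_0\,\partial_q\zeta$ at $\zeta=0$. If it has a pole, the same argument for $1/t$ gives $\partial_q\zeta=0$. In both cases the direction is focal.

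\medskip
\noindent\textbf{Step 2}: \emph{The interior string carries $\mathcal J$ to $\mathcal J'$}. Take a ramified branch of $x$. Let $\Bbbk_1$ be the algebraic closure of any compositum of $\Bbbk$ and $L$ in which they are algebraically independent over $F$. The derivations of $\Bbbk$ extend to $\Bbbk_1$ by the chain rule, and Taylor's formula embeds $L$ in $\Bbbk_1[[\zeta]]$. Looking at the lowest terms in $\zeta$, we see that $L$ and $\Bbbk((\zeta^{1/e}))$ are algebraically independent over $F$. By Lemma~\ref{lem:indep} we obtain an embedding of $LK$. By \eqref{eq:inter} it extends to $LKK'$, and this gives a branch of $x'$.

This branch is ramified. Otherwise choose a substitution $g$, multiplying a root of $\zeta$ by a root of unity, such that $gx\ne x$. It fixes $LK'$. By \eqref{eq:inter}, $gx$ is algebraic over $LK'$, hence over $LK$. But $gx$ is transcendental over $K(\xi)$ by Lemma~\ref{lem:pair}, and remains so over $LK$ by the independence just noted.

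As the branch and the compositum vary, these directions are dense in $\mathcal J$ viewed over $L$. So the derivative of the interior string maps $\mathcal J$ into $\mathcal J'$. By symmetry it maps $\mathcal J$ onto $\mathcal J'$.

\medskip
\noindent\textbf{Step 3}: \emph{Conclusion}. Transport $\mathcal J$ to the right node of the first interior block. The resulting cone is defined over the field of that block. By Step 2, it is also defined over the field of the rest of the interior string, or over $F'$ if the rest is empty. By Fact~\ref{fact:disjoint}, it is defined over the field of the node. The continuations through the block form an irreducible family, by Proposition~\ref{prop:galois}. So all generic continuations with the same right end give the same cone.

In the notation of Lemma~\ref{lem:two}, the pull-back of $\mathcal J$ to $TW_M$ is thus invariant under $\sigma$. It is obviously invariant under $\iota$. By \eqref{eq:two} and Lemma~\ref{lem:unipotent}, applied to its closure at a generic fold, it is invariant under $R$.

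In particular, reflection in $M$ takes the characteristic field of the tangent lines of $S$ to a focal field. Lemma~\ref{lem:berger} now says that $S$ is a quadric, which is false. If $M$ is transcendental, we apply that lemma to the formal germs of $M$ and $S$ at their generic points on a common generic line. These germs are defined over a compositum, taken over $F$, of the field of the incidence with $M$ and the field of the tangent lines of $S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:billiards}}

Suppose that there is an absolutely periodic trajectory, with $k$ reflections and period $T$. By analyticity, all neighbouring trajectories with the same indices have the same period. Thus, identically,
\[
x_{j+k}=x_j,\qquad\xi_{j+k}=\xi_j,\qquad\sum_{j=1}^k\xi_j\cdot(x_{j+1}-x_j)=T>0.
\]
After one period, no step enlarges the field. By Proposition~\ref{prop:adm}, no transcendental mirror occurs. By Proposition~\ref{prop:galois}, every step after the first period has degree one. But a step which begins a new block has degree at least two, and so has every step along a ray to a higher mirror. Hence the whole trajectory is a single quadric block.

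Its field is $F(\delta_1,\dots,\delta_r)$, where $F$ is the field of a ray, and the $\delta_i$ are independent square roots of even functions of $\xi$. So $(\xi,\delta_i)\mapsto(-\xi,-\delta_i)$, with the unoriented line kept fixed, defines an automorphism over $\C$. It fixes every $x_j$ and reverses every $\xi_j$. It therefore sends the constant $T$ to $-T$. This contradiction proves Theorem~\ref{thm:billiards}, and with it Theorem~\ref{thm:main}.\qed

\appendix
\section{Caustics: proof of Lemma~\ref{lem:berger}}\label{app:berger}

We work at generic points. Let a line of direction $\xi$ touch $S$ at a point with normal $\eta$, and let it meet $M$ at $x$, with $w=\xi\cdot\nu\ne0$. Denote by $\eta^T$ the projection of $\eta$ to $T_xM$.

\medskip
\noindent\textbf{Step 1}: \emph{The tangent cones are quadratic}. Along the characteristic field, $\xi$ varies by $\eta$, and $x$ varies by a non-zero vector $X\in T_xM\cap\operatorname{span}(\xi,\eta)$. Differentiate the reflected direction $\xi-2w\nu$, and reflect the result back in $T_xM$. We obtain $\eta+2U$, where $U=(\xi\cdot\Sh X)\nu-w\Sh X$. The reflected field is focal exactly when $U\in\operatorname{span}(\xi,\eta)$. Since $U\cdot\xi=\eta\cdot\xi=0$, this makes $U$ proportional to $\eta$, and $\Sh X$ proportional to $\eta^T$. Hence
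\[
\Sh^{-1}\eta^T=c\,\eta+c'\xi,\qquad c\ne0.
\]
Put $B(\eta)=\eta^T\cdot\Sh^{-1}\eta^T$. Fix $x$, and let $\eta$ run over the normals of the hyperplanes through $x$ which touch $S$. They form a cone with conormal $\xi$, so $\xi\cdot\dr\eta=0$. Multiplying the last display by $\eta$ and by $\dr\eta$, we find that $B(\eta)/(\eta\cdot\eta)=c$ is constant on this cone. The cone is therefore contained in the zero set of
\[
\Phi_x(\eta)=B(\eta)-c(x)\,\eta\cdot\eta .
\]
It is not linear, because $\xi$ varies along it. So $\Phi_x$ is irreducible and the cone is Zariski dense in its zero set. Note that $\Phi_x(\nu)=-c\ne0$.

\medskip
\noindent\textbf{Step 2}: \emph{$S$ is a quadric}. Let $\dr$ denote differentiation along $M$ at fixed $\eta$, and put $\varpi=\eta\cdot\dr x$. Moving $x$ within a tangent hyperplane of $S$ preserves the equation $\Phi_x(\eta)=0$. Hence $\dr\Phi\wedge\varpi\equiv0$ modulo $\Phi$. The $m$ components of $\varpi$ form a regular sequence in $\C[\eta]/(\Phi_x)$, because $\Phi_x(\nu)\ne0$. Since $m\ge2$, exactness of the Koszul complex gives
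\[
\dr\Phi=\Phi\,\chi+\ell(\eta)\,\varpi,
\]
where $\chi$ is a one-form on $M$ and $\ell$ is linear in $\eta$. Differentiating,
\[
\Phi\,\dr\chi+(\dr\ell-\ell\chi)\wedge\varpi=0.
\]
Putting $\eta=\nu$ shows that $\dr\chi=0$. After multiplying $\Phi$, and with it $B$ and $c$, by a function of $x$, we may assume that $\chi=0$. Then $\dr\ell\wedge\varpi=0$ for all $\eta$. As $m\ge2$, this forces $\dr\ell=\gamma\varpi$, and a further differentiation shows that $\gamma$ is constant. Consequently the quadratic form
\[
\Psi(\eta,h)=\Phi_x(\eta)+(h-x\cdot\eta)\,\ell(\eta)+\tfrac\gamma2(h-x\cdot\eta)^2
\]
does not depend on $x$. It vanishes on the tangent hyperplanes $\{y:y\cdot\eta=h\}$ of $S$. Since $S$ is curved, it is the dual of a quadric, and hence a quadric.

\medskip
\noindent\textbf{Step 3}: \emph{$M$ is a quadric}. We have $\Psi(\nu,x\cdot\nu)=-c$. The differential of the left-hand side is twice the polar form of $\Phi_x$ evaluated on $(\nu,\dr\nu)$, which vanishes. So $c$ is constant, and the tangent hyperplanes of $M$ satisfy the non-trivial quadratic equation $\Psi(\eta,h)+c\,\eta\cdot\eta=0$. Since $M$ is curved, it too is a quadric.

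All the steps apply equally to formal power series over an algebraically closed field of characteristic zero.\qed

\end{document}
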